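\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\avg}{\frac1p\sum_{j=1}^p}

\begin{document}

\title{The Error Distribution of Lasso by Complex Perturbation Bootstrap:\\ Uniform Consistency up to the Sharp Dimension Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known consistency results for bootstrapping the Lasso need a fixed dimension or a very sparse regression vector. We consider heteroscedastic linear regression with $n$ observations, $p\to\infty$ covariates and an arbitrary regression vector of bounded norm. The covariates have an unknown, well conditioned, sub-Gaussian distribution, and $p$ may exceed $n$. We show that a perturbation bootstrap with complex weights estimates the joint distribution, across coordinates, of the Lasso estimates and their errors, uniformly over this class. It uses a vanishing fraction of held-out observations and applies to any estimator of comparable accuracy fitted to the rest. It also covers the full-sample Lasso when $p/n$ is small or the penalty constant is large. The method gives confidence intervals with the nominal average coverage and a selection rule that controls the false discovery proportion. We also find the exact range of dimensions in which the problem can be solved: for $p\ge n$, uniformly consistent estimation is possible if and only if $p/n=(\log p)^{o(1)}$. When $p$ is proportional to $n$, the minimax risk lies between two negative powers of $\log p$.
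\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that the responses $y_1,\dots,y_n$ satisfy
\begin{equation}\label{eq:model}
y_i=X_i'\beta+\epsilon_i,\qquad i=1,\dots,n,
\end{equation}
where $\beta\in\R^p$ is unknown, the pairs $(X_i,\epsilon_i)$ are independent, and the law of $\epsilon_i$ may depend on $X_i$. The Lasso of Tibshirani (1996), with penalty $\lambda_n>0$, is
\begin{equation}\label{eq:lasso}
\hat\beta_n\in\operatorname*{arg\,min}_{t}\Big[\sum_{i=1}^n(y_i-X_i't)^2+\lambda_n\sum_{j=1}^p|t_j|\Big].
\end{equation}
To draw inferences from $\hat\beta_n$, one has to learn from the data how its errors are distributed.

For fixed $p$, Knight and Fu (2000) found the limit law of $\sqrt n(\hat\beta_n-\beta)$. Chatterjee and Lahiri (2010, 2011) showed that the residual bootstrap misses this law and repaired it by thresholding. Camponovo (2015) repaired the paired bootstrap. Das and Lahiri (2019) [hereafter DL(19)] gave a perturbation bootstrap that tolerates heteroscedasticity and needs no model for the covariates. Extensions to growing $p$ work in regimes where the Lasso recovers a small true support [cf.\ Das, Chatterjee and Lahiri (2019), Choudhury and Das (2026)].

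All these methods first separate the zero coefficients from the others. This cannot be done when coefficients are of order $n^{-1/2}$, which is their typical size when $p$ is proportional to $n$ and a fixed fraction of the covariates is active. Indeed, the law of one prescribed Lasso coordinate has no uniformly consistent estimator, even for orthogonal designs [cf.\ P\"otscher and Leeb (2009)]. Moreover, when $p$ is proportional to $n$, ordinary resampling fails even for smooth estimators [cf.\ El Karoui and Purdom (2018), Clart\'e et al.\ (2024)].

In this paper we show that both obstacles can be overcome for the distribution of the errors \emph{across} coordinates. Put $N=\max(n,p)$. For $b\in\R^p$, let
\begin{equation}\label{eq:H}
H(b)=\text{the empirical distribution of }\big(\sqrt N(b_j-\beta_j),\ \sqrt p\,b_j\big),\quad j=1,\dots,p.
\end{equation}
Thus $H(\hat\beta_n)$ is the joint law, given the data, of the error and the estimate at a uniformly chosen coordinate. It determines how many intervals $\hat\beta_{n,j}\pm r$ cover their targets, and how many false discoveries are made at every threshold.

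We construct a perturbation bootstrap that estimates this law with no assumption of sparsity or minimal signal strength, and with no knowledge of the design covariance beyond bounds on its eigenvalues. The method is uniformly consistent whenever $p\to\infty$ and $p\le n(\log p)^{o(1)}$. We also prove that no method is uniformly consistent when $p\ge n(\log p)^{a}$, for any fixed $a>0$.

The closest earlier results are the following. In proportional dimension, Miolane and Montanari (2021) and Celentano, Montanari and Wei (2023) characterize the distribution of the Lasso for Gaussian designs, and the resulting inference uses the population covariance. Knowledge of that covariance has been removed for right-rotationally invariant designs by Li and Sur (2023), and for Gaussian designs with invertible sample covariance by Chen, Liu and Mukherjee (2024). Knockoffs need $p\le n$ or the law of the covariates [cf.\ Barber and Cand\`es (2015), Cand\`es et al.\ (2018)], while the false discovery control of Javanmard and Javadi (2019) needs strong sparsity. With a general unknown covariance and $p>n$, Kong and Valiant (2018) estimate the explained variance, and Lu (2026) studies linear functionals. Fan et al.\ (2026) estimate the distribution of the coefficients from $n=o(p)$ observations, when the coefficients are drawn independently from a sub-Gaussian prior. The preprint arXiv:2612.26386 treats averages $p^{-1}\sum_j\varphi(\beta_j)$ of bounded coefficients under a Haar-distributed orientation. Here $\beta$ is deterministic and may be aligned with the design covariance in any way, and the target also records which estimate goes with which coefficient.

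Our construction borrows several ideas. Cancelling real noise with imaginary noise goes back to Stefanski (1989). Random phases were used to remove terms with repeated indices by Kane et al.\ (2012). Replacing an unknown inverse covariance by a polynomial follows Kong and Valiant (2018). The upper bound is proved by Lindeberg's replacement method. The lower bound combines a layered Gaussian design with a high-frequency perturbation of the kind used in deconvolution [cf.\ Carroll and Hall (1988), Fan (1991)].

Section \ref{sec:method} describes the bootstrap. Section \ref{sec:main} states the results, Section \ref{sec:proofs} proves them, and Section \ref{sec:conc} concludes.

\section{Description of the Bootstrap Method}\label{sec:method}

We first explain informally why real weights are unsuitable, and then define the method. Throughout, $\iota=\sqrt{-1}$, and a prime denotes transposition without conjugation.

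\subsection{Real Perturbation Weights}

The perturbation bootstrap [cf.\ Jin, Ying and Wei (2001)] starts from the criterion $\sum_iG_i^*(y_i-X_i't)^2$. After rescaling, the weights of DL(19) have mean $1$ and variance $1$, so they add a second copy of the sampling noise. This is useful when an accurate centre is available. In our setting there is none, because the noise in each coordinate is as large as the coefficient itself.

For example, take identically distributed observations with $\E X_iX_i'=I$, and weights of mean $1$. Then $U_j=n^{-1/2}\sum_iG_i^*X_{ij}y_i$ has mean $\sqrt n\beta_j$, and
\[
\E(U_j-\sqrt n\beta_j)^2=\E (G_1^{*})^2\;\E(X_{1j}^2y_1^2)-\beta_j^2 .
\]
Real weights have $\E(G_1^*)^2\ge1$, so the empirical distribution of the $U_j$ is a blurred version of that of the $\sqrt n\beta_j$. Complex weights can have $\E(G_1^*)^2=0$, and then the blur is invisible to holomorphic test functions. When the covariance is unknown, each observation enters the estimator several times. We therefore make all the higher moments vanish too.

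\subsection{Complex Perturbation Bootstrap}

Let $G_1^*,G_2^*,\dots$ be independent copies of $G^*=2e^{\iota\Phi}$, independent of the data, where $\Phi$ has density $(1+\cos\phi)/(2\pi)$ on $[-\pi,\pi]$. Then
\begin{equation}\label{eq:G}
|G^*|=2,\qquad \E G^*=1,\qquad \E (G^*)^k=0\quad\text{for every }k\ge2 .
\end{equation}
Let $p\ge3$ and $3\le m\le n/2$. Hold out the first $m$ observations, and let $b$ be an estimator, such as the Lasso, computed from the others. With $K$ the constant in conditions (A.1)--(A.3) below, and $c_0>0$ a small constant depending only on $K$, set
\begin{equation}\label{eq:tuning}
\begin{gathered}
\kappa=N/m,\qquad \ell=\min(m,p),\qquad \eta=\ell^{-1/12},\\
L=\max\big\{2,(\log\ell)^{c_0/\log\kappa}\big\},\qquad d=\lceil5K^4\log L\rceil .
\end{gathered}
\end{equation}
Starting from $\beta_0^*=b$, take $d$ gradient steps on the perturbed criterion:
\begin{equation}\label{eq:gd}
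\beta^*_{k+1}=\beta_k^*+\frac1{K^2m}\sum_{i=1}^mG_i^*X_i(y_i-X_i'\beta_k^*),\qquad T^*=\sqrt N(b-\beta_d^*)\in\Cx^p .
\end{equation}
For real $t$ and $u$, define
\begin{equation}\label{eq:Psi}
h_t(z)=\frac{e^{\iota tz}}{1+\eta^2|e^{\iota tz}|^2},\qquad
\Psi(t,u)=\avg h_t(T_j^*)\,e^{\iota u\sqrt p\,b_j}.
\end{equation}
The function $\Psi$ estimates the characteristic function of $H(b)$. For a probability measure $Q$ on $\R^2$ with characteristic function $\varphi_Q$, put
\[
J(Q)=\int_{[-L,L]^2}|\varphi_Q-\Psi| .
\]
The bootstrap estimator $\hat H$ is any measurably chosen probability measure with $J(\hat H)\le\inf_QJ(Q)+L^{-2}$. It can be taken to have finitely many rational atoms and rational masses, since such measures are weakly dense and $J$ is weakly continuous.

A single draw of the weights suffices. Computing $T^*$ takes $O(dmp)$ operations, and minimizing $J$ is a convex problem.

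\section{Main Results}\label{sec:main}

\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean and operator norms, and $B^\delta$ for the open $\delta$-neighbourhood of a set $B$. The Prokhorov metric is
\[
\rho(P,Q)=\inf\{\delta>0:\ P(B)\le Q(B^\delta)+\delta\text{ for all Borel }B\}.
\]
Let $\mathscr E$ be the sigma-field generated by $\{(X_i,y_i):i>m\}$, and put $D=\sqrt{N/p}\,\|b-\beta\|$. For $K\ge2$, let $\mathcal P(K)$ be the class of models \eqref{eq:model} that satisfy the following conditions for all $i$:
\begin{enumerate}[label=(A.\arabic*)]
\item $\E\exp\{(u'X_i)^2/K^2\}\le2$ and $\E(u'X_i)^2\ge K^{-2}$ for every unit vector $u\in\R^p$.
\item $\E X_i\epsilon_i=0$ and $\E\epsilon_i^4\le K^4$.
\item $\|\beta\|\le K$.
\end{enumerate}
The observations need not be identically distributed, and no independence is assumed among the coordinates of $X_i$. Condition (A.2) allows heteroscedastic errors. It also allows a nonlinear regression function, in which case $\beta$ gives the best linear predictor. The letters $c,C,c_1,C_1,\dots$ denote positive constants that depend only on $K$, unless stated otherwise.

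\subsection{Results on distributional consistency}

The first theorem is a finite-sample bound that holds for any estimator.

\begin{theo}\label{thm:main}
There are $c_0$ and $C$ such that, for every model in $\mathcal P(K)$ and every $\mathscr E$-measurable $b$,
\[
\E\big[\rho^2(\hat H,H(b))\,\big|\,\mathscr E\big]\le \frac{C(1+D^2)}{L}\qquad\text{on the event }\{\|b\|\le K\}.
\]
Moreover, $L\to\infty$ whenever $p\to\infty$ and $\log(N/m)=o(\log\log p)$.
\end{theo}

If $p\ge n$, then $D\le2K$ automatically. So the theorem applies to every estimator of bounded norm, however it was tuned on the observations $i>m$. Next we specialize to the Lasso, with a penalty of the order used in DL(19).

\begin{theo}\label{thm:lasso}
Suppose that $p\to\infty$, $p\le Kn$, $\lambda_n/\sqrt n\to\lambda_0\in(0,\infty)$ and $\log(n/m)=o(\log\log p)$. Let $b$ be a Lasso solution with penalty $\lambda_n$ for the observations $i>m$. Run the bootstrap with a sufficiently large constant $K'=K'(K,\lambda_0)$ in place of $K$. Then the following hold uniformly over $\mathcal P(K)$.
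\begin{enumerate}[label=(\alph*)]
\item $\Pb(\|b\|\le K')\to1$, $D=O_p(1)$, and $\rho(\hat H,H(b))=O_p(L^{-1/2})=o_p(1)$.
\item There are $c_1$ and $C_1$ such that, if $p\le c_1n$ or $\lambda_0\ge C_1$, the full-sample Lasso satisfies $(N/p)\|\hat\beta_n-b\|^2=O_p(m/n)$ and
\[
\rho\big(\hat H,H(\hat\beta_n)\big)=O_p\big(L^{-1/2}+(m/n)^{1/3}\big).
\]
\end{enumerate}
\end{theo}

For instance, with $m=\lfloor n/\log\log p\rfloor$ the held-out fraction and both error bounds tend to zero.

\subsection{Confidence intervals and false discoveries}

Let $\hat\beta$ be any estimator, possibly computed from all the data. Define the observable margin
\begin{equation}\label{eq:delta}
\delta=L^{-1/4}+\big(2N\|\hat\beta-b\|^2/p\big)^{1/3}.
\end{equation}
The second term vanishes if $\hat\beta=b$. For $\hat\beta=\hat\beta_n$, it is $o_p(1)$ in the setting of Theorem \ref{thm:lasso}(b) when $m=o(n)$.

Fix $\alpha\in(0,1)$. Let $q(\cdot)$ and $\hat q(\cdot)$ be the quantile functions of the absolute value of the first coordinate under $H(\hat\beta)$ and $\hat H$, set to $+\infty$ at levels above $1$. Define the intervals
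\[
I_j=\big\{x:\ \sqrt N|x-\hat\beta_j|\le\hat q(1-\alpha+\delta)+\delta\big\}.
\]
For $u\ge0$, let $S_u=\{j:\sqrt p|\hat\beta_j|>u\}$. Call $j\in S_u$ a false discovery if $\beta_j\hat\beta_j\le0$, that is, if $\beta_j$ is zero or has the opposite sign. The number of false discoveries is $V(u)=pH(\hat\beta)(B_u)$, where
\[
B_u=\big\{(t,a):\ |a|>u,\ a(a-t\sqrt{p/N})\le0\big\}.
\]
Put $\hat V(u)=p\{\hat H(B_u^\delta)+\delta\}$. Let $\hat S$ be the largest set $S_u$ with $\hat V(u)\le\alpha|S_u|$, or the empty set if there is none.

\begin{theo}\label{thm:inf}
In the setting of Theorem \ref{thm:main}, on $\{\|b\|\le K\}$, both statements below hold with conditional probability at least $1-C(1+D^2)L^{-1/2}$ given $\mathscr E$.
\begin{enumerate}[label=(\alph*)]
\item We have $\beta_j\in I_j$ for at least $(1-\alpha)p$ indices $j$. The half-length of the intervals is at most $\{q(1-\alpha+2\delta)+2\delta\}/\sqrt N$.
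\item $V(u)\le\hat V(u)$ for all $u\ge0$, so $\hat S$ contains at most $\alpha|\hat S|$ false discoveries. Moreover, $\hat S\supseteq S_u$ for every $u\ge2\delta$ such that
\[
\#\big\{j:\ \sqrt p|\hat\beta_j|>u-2\delta,\ \ \sqrt p\,\mathrm{sgn}(\hat\beta_j)\beta_j<3\delta\big\}+2\delta p\le\alpha|S_u| .
\]
\end{enumerate}
\end{theo}

\begin{remark}
An oracle who knew $\beta$ would use the half-length $q(1-\alpha)/\sqrt N$ and the largest $S_u$ with $V(u)\le\alpha|S_u|$. Theorem \ref{thm:inf} matches both choices up to the margin $\delta$. Part (a) concerns average coverage in the sense of Nychka (1988), and holds for the realized data set. It makes no claim about a prescribed coordinate. Part (b) is informative when a non-negligible fraction of the covariates is active.
\end{remark}

\subsection{The largest possible dimension}

Let $H^0$ be the empirical distribution of $\sqrt p\beta_1,\dots,\sqrt p\beta_p$, and put
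\[
R_n=\inf_{\tilde H}\ \sup_{\mathcal P(K)}\ \E\rho(\tilde H,H^0),
\]
where the infimum is over all estimators, including randomized ones. For any estimator $\hat\beta$, the measure $H^0$ is the image of $H(\hat\beta)$ under the $\sqrt2$-Lipschitz map $(t,a)\mapsto a-t\sqrt{p/N}$. Hence the minimax risk of estimating $H(\hat\beta)$ is at least $R_n/\sqrt2$.

\begin{theo}\label{thm:sharp}
Let $K\ge4$, $p\to\infty$ and $n\le Kp$.
\begin{enumerate}[label=(\alph*)]
\item $R_n\to0$ if and only if $\log(N/n)=o(\log\log p)$.
\item If also $p\le Kn$, then $c(\log p)^{-1/2}\le R_n\le C(\log p)^{-c}$ for all large $p$.
\end{enumerate}
The upper bounds are attained by the complex perturbation bootstrap. The lower bounds hold even for identically distributed Gaussian covariates with independent Gaussian errors.
\end{theo}

\begin{remark}
Suppose that $p/n\to\infty$. For any penalty, including a cross-validated one, the Lasso has a solution with at most $n$ non-zero coordinates [cf.\ Tibshirani (2013)]. This solution satisfies $\rho(H(\hat\beta_n),H(0))\le n/p$. Theorem \ref{thm:main} with $b=0$ therefore covers the full-sample Lasso for $p/n=(\log p)^{o(1)}$. Beyond that range, Theorem \ref{thm:sharp} shows that even the marginal distribution of its errors cannot be estimated uniformly consistently.
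\end{remark}

\section{Proofs}\label{sec:proofs}

We write $\|\cdot\|_{L^k}$ for the $L^k$ norm of a random variable. For $z=x+\iota y$, put $\partial=(\partial_x-\iota\partial_y)/2$ and $\bar\partial=(\partial_x+\iota\partial_y)/2$. Lemmas \ref{lem:design}--\ref{lem:smooth} serve the upper bounds, and Lemmas \ref{lem:mu} and \ref{lem:twoprior} the lower bounds. The theorems are proved after them.

\begin{lem}\label{lem:design}
Assume (A.1), and let $X_I$ be the matrix with rows $X_i'$, $i\in I$.
\begin{enumerate}[label=(\roman*)]
\item The eigenvalues of $\Sigma_i=\E X_iX_i'$ lie in $[K^{-2},K^2]$. For $v\in\Cx^p$ and $k\ge1$, we have $\|v'X_i\|_{L^k}\le C\sqrt k\|v\|$ and $\big\|\,\|X_i\|\,\big\|_{L^k}\le C\sqrt{p+k}$.
\item $\Pb\{\|X_I\|^2>C(|I|+p)\}\le e^{-|I|-p}$.
\item Let $p\le Kn$ and $|I|\ge n/2$. With probability at least $1-2e^{-cn}$, we have $\|X_Iv\|^2\ge cn\|v\|^2$ for all $v\in\R^p$ with at most $c_1n$ non-zero coordinates.
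\end{enumerate}
\end{lem}

\begin{proof}
The first two claims in (i) are immediate from (A.1). For a unit vector $u$, we have $\E\exp(\|X_Iu\|^2/K^2)\le2^{|I|}$. A $1/2$-net of the sphere with at most $5^p$ points then gives
\[
\Pb(\|X_I\|>2x)\le5^p\,2^{|I|}e^{-x^2/K^2}.
\]
This yields (ii) and, with $|I|=1$, the rest of (i).

For (iii), Bernstein's inequality gives $\|X_Iu\|^2\ge n/(4K^2)$ with probability at least $1-e^{-c'n}$, for each unit $u$. Let $s=\min(p,\lfloor c_1n\rfloor)$. The $s$-sparse unit vectors have an $\varepsilon$-net with at most $\{3eKn/(\varepsilon s)\}^s$ points. By (ii), we may assume that $\|X_I\|\le C\sqrt n$. Choose $\varepsilon$ with $C\varepsilon\le1/(4K)$, and then $c_1\le1$ so small that the net has at most $e^{c'n/2}$ points. A union bound gives (iii).
\end{proof}

\begin{lem}\label{lem:h}
Let $|t|\le L$ and $\psi_t(z)=|e^{\iota tz}|^2/(1+\eta^2|e^{\iota tz}|^2)$. Then $|h_t|\le1/(2\eta)$, all partial derivatives of $h_t$ and $\psi_t$ of orders one to three are bounded by $CL^3\eta^{-2}$, and
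\[
\partial\bar\partial\psi_t\le L^2\psi_t,\qquad|\partial\bar\partial h_t|\le\eta L^2\psi_t .
\]
\end{lem}

\begin{proof}
With $w=ty-\log\eta$, we have $h_t=e^{\iota tx}/(2\eta\cosh w)$ and $\psi_t=\eta^{-2}/(1+e^{2w})$. This gives the first two claims. With $s=|e^{\iota tz}|^2$, differentiation gives
\[
\partial\bar\partial\psi_t=\frac{t^2s(1-\eta^2s)}{(1+\eta^2s)^3},\qquad
\partial\bar\partial h_t=-\frac{2t^2\eta^2s\,e^{\iota tz}}{(1+\eta^2s)^3}.
\]
The inequalities follow because $2\eta\sqrt s\le1+\eta^2s$.
\end{proof}

In the next two lemmas we condition on $\mathscr E$, so that $b$ is a fixed vector with $\|b\|\le K$, and we assume that $d\le N$. The symbol $\Lambda$ denotes a quantity of the form $\kappa^{Cd}$, where $C$ depends only on $K$ and may change from line to line. Since $\kappa\ge2$, it absorbs constants and factors such as $d^C$ and $(C\kappa)^d$.

Put $\gamma=K^{-2}$, $\Delta=\beta-b$ and $r_i=y_i-X_i'b$. Then $\E r_i^4\le C$ and $\E X_ir_i=\Sigma_i\Delta$. For $\omega=(S,g)\in\Cx^{p\times p}\times\Cx^p$, define polynomials $Y_k(\omega)$ by
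\[
Y_0=0,\qquad Y_{k+1}=(I-\gamma S)Y_k+\gamma g .
\]
We pass from the population to the perturbed sample one observation at a time. For $0\le i\le m$, let
\[
\omega_i=\frac1m\sum_{l\le i}G_l^*(X_lX_l',X_lr_l)+\frac1m\sum_{i<l\le m}(\Sigma_l,\Sigma_l\Delta),\qquad z_i=-\sqrt N\,Y_d(\omega_i).
\]
Then $z_m=T^*$. The vector $z_0$ is real, and $Y_d(\omega_0)=\Delta-(I-\gamma\bar\Sigma)^d\Delta$ with $\bar\Sigma=m^{-1}\sum_{l\le m}\Sigma_l$. Hence
\begin{equation}\label{eq:z0}
\avg\big|z_{0j}-\sqrt N(b_j-\beta_j)\big|\le(1-K^{-4})^dD\le DL^{-5}.
\end{equation}
Define the decreasing sequence of events
\[
\Omega_i=\Big\{\Big\|\sum_{l\le i}X_lX_l'\Big\|\le C_2N,\ \ \sum_{l\le i}r_l^2\le C_2m\Big\}.
\]
For large $C_2$, Lemma \ref{lem:design}(ii) and Chebyshev's inequality give $\Pb(\Omega_m^c)\le C/m$. Let $\E_i$ and $\mathrm{Var}_i$ denote expectation and variance given $\{(X_l,r_l,G_l^*):l<i\}$. The variance of a complex variable $W$ is $\E|W-\E W|^2$.

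\begin{lem}\label{lem:step}
Let $f:\Cx\to\Cx$ be smooth, with partial derivatives of orders one to three bounded by $M$. Let $a_1,\dots,a_p$ be constants with $|a_j|\le1$. On $\Omega_{i-1}$,
\begin{equation}\label{eq:drift}
\E_i f(z_{ij})-f(z_{i-1,j})=v_{ij}\,\partial\bar\partial f(z_{i-1,j})+e_{ij},
\end{equation}
where $0\le v_{ij}\le\Lambda/m$ and $p^{-1}\sum_j|e_{ij}|\le M\Lambda/(m\sqrt\ell)$. Moreover, on $\Omega_{i-1}$,
\begin{equation}\label{eq:var}
\mathrm{Var}_i\Big(\avg a_jf(z_{ij})\Big)\le\frac{M^2\Lambda}{m\sqrt\ell}.
\end{equation}
\end{lem}

\begin{proof}
All moments in this proof are taken under $\E_i$. Write $X=X_i$ and $r=r_i$. Remove the $i$th term by setting
\[
\omega^\circ=(S,g)=\omega_{i-1}-m^{-1}(\Sigma_i,\Sigma_i\Delta),\qquad z^\circ=-\sqrt NY_d(\omega^\circ).
\]
Put $A=I-\gamma S$ and $a=1+\|S\|\ge\|A\|$. These quantities are fixed by the conditioning. On $\Omega_{i-1}$ we have $a+\|g\|\le C\kappa$, and so $\|Y_k(\omega^\circ)\|\le\Lambda$ for $k\le d$.

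\emph{Step 1: the size of an increment.} For $w\in\Cx$, let
\[
F_k(w)=Y_k\big(\omega^\circ+wm^{-1}(XX',Xr)\big)-Y_k(\omega^\circ),\qquad
\varrho_k(w)=r-X'Y_k(\omega^\circ)-X'F_k(w).
\]
The recursion for $Y_k$ gives $F_{k+1}=AF_k+(\gamma w/m)X\varrho_k$. Therefore
\begin{equation}\label{eq:F}
F_k(w)=\frac{\gamma w}m\sum_{l<k}A^{k-1-l}X\varrho_l(w).
\end{equation}
Put $R=\max_{k<d}|r-X'Y_k(\omega^\circ)|$ and $\xi=2\|X\|^2/m$. For $|w|\le2$ and $k<d$, \eqref{eq:F} implies
\[
|\varrho_k|\le R+\xi\sum_{l<k}a^{k-1-l}|\varrho_l| .
\]
Since $\xi\sum_{l<k}a^{k-1-l}(a+\xi)^l=(a+\xi)^k-a^k$ and $a\ge1$, induction gives $|\varrho_k|\le R(a+\xi)^k$. Thus, for any $v\in\Cx^p$ fixed by the conditioning,
\[
|v'F_d(G_i^*)|\le\frac2m\,R\,(a+\xi)^d\sum_{k<d}|v'A^kX| .
\]
By Lemma \ref{lem:design}(i), we have $\|R\|_{L^4}\le\Lambda$ and $\|v'A^kX\|_{L^{24}}\le\Lambda\|v\|$. The same lemma gives $\|(a+\xi)^d\|_{L^{24}}\le\{a+C(p+d)/m\}^d\le\Lambda$. H\"older's inequality now yields
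\begin{equation}\label{eq:L3}
\|v'F_d(G_i^*)\|_{L^3}\le\Lambda\|v\|/m .
\end{equation}
In particular, $\zeta=z_i-z^\circ=-\sqrt NF_d(G_i^*)$ satisfies
\begin{equation}\label{eq:zeta}
v_{ij}:=\E_i|\zeta_j|^2\le\Lambda/m,\qquad\E_i|\zeta_j|^3\le\Lambda m^{-3/2}.
\end{equation}

\emph{Step 2: cancellation.} Each coordinate of $F_d(w)$ is a polynomial in $w$ without constant term. So its square has no terms of degree below two. Integrating first over $G_i^*$ and using \eqref{eq:G}, we get
\begin{equation}\label{eq:cancel}
\E_i\zeta_j^2=0,\qquad\E_iF_d(G_i^*)=\E_i\frac{dF_d}{dw}(0)=\frac1m\frac{dQ}{ds}(0),
\end{equation}
where $Q(s)=Y_d(\omega^\circ+s(\Sigma_i,\Sigma_i\Delta))$. The last equality holds because the differential of $Y_d$ at $\omega^\circ$ is linear.

The polynomial $Q$ has norm at most $\Lambda$ on the complex disc $|s|\le1$. By Cauchy's estimate, so have all its coefficients. Hence $\zeta^\circ=z_{i-1}-z^\circ=-\sqrt N\{Q(1/m)-Q(0)\}$ satisfies
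\begin{equation}\label{eq:zetao}
\avg|\zeta_j^\circ|^2\le\frac{\Lambda}{pm},\qquad\avg|\E_i\zeta_j-\zeta_j^\circ|\le\Lambda m^{-3/2}.
\end{equation}

\emph{Step 3: Taylor expansion.} Expand $f$ at $z_j^\circ$. By \eqref{eq:cancel}, the terms in $\zeta_j^2$ and $\bar\zeta_j^2$ have mean zero. With all derivatives evaluated at $z_j^\circ$, we obtain
\begin{align*}
\E_if(z_{ij})&=f(z_j^\circ)+\partial f\,\E_i\zeta_j+\bar\partial f\,\overline{\E_i\zeta_j}+v_{ij}\,\partial\bar\partial f+O(M\E_i|\zeta_j|^3),\\
f(z_{i-1,j})&=f(z_j^\circ)+\partial f\,\zeta_j^\circ+\bar\partial f\,\overline{\zeta_j^\circ}+O(M|\zeta_j^\circ|^2).
\end{align*}
Moving the argument of $\partial\bar\partial f$ to $z_{i-1,j}$ costs $O(Mv_{ij}|\zeta_j^\circ|)$. Subtract the two lines and apply \eqref{eq:zeta} and \eqref{eq:zetao}. This proves \eqref{eq:drift}.

The variance in \eqref{eq:var} is at most the second absolute moment of $p^{-1}\sum_ja_j\{f(z_{ij})-f(z_j^\circ)\}$. The first-order part of this average is $v_1'\zeta+\overline{v_2'\zeta}$, where $v_1$ and $v_2$ are fixed by the conditioning and have norm at most $CM/\sqrt p$. By \eqref{eq:L3}, its second absolute moment is at most $M^2\Lambda/(pm)$. The $j$th remainder is at most $CM\min(|\zeta_j|,|\zeta_j|^2)\le CM|\zeta_j|^{3/2}$. By Jensen's inequality and \eqref{eq:zeta}, the average remainder has second absolute moment at most $M^2\Lambda m^{-3/2}$. This proves \eqref{eq:var}.
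\end{proof}

\begin{lem}\label{lem:cf}
For all $|t|\le L$ and $u\in\R$,
\[
\E\big|\Psi(t,u)-\varphi_{H(b)}(t,u)\big|\le DL^{-4}+\eta\,e^{\Lambda L^2}.
\]
\end{lem}

\begin{proof}
Let $\tau$ be the first $i$ at which $\Omega_i$ fails, with $\tau=m$ if there is none. Then $\{\tau\ge i\}=\Omega_{i-1}$ for $1\le i\le m$. We apply Lemma \ref{lem:step} with $M=CL^3\ell^{1/6}$, first to $\psi_t$ and then to $h_t$.

Let $q_i=\E\,p^{-1}\sum_j\psi_t(z_{i\wedge\tau,j})$. As $z_0$ is real, $q_0\le1$. Lemma \ref{lem:h} and \eqref{eq:drift} give
\[
q_i\le\Big(1+\frac{\Lambda L^2}m\Big)q_{i-1}+\frac{M\Lambda}{m\sqrt\ell}.
\]
Iterating and enlarging $\Lambda$, we obtain $\max_iq_i\le e^{\Lambda L^2}$.

Now put $a_j=e^{\iota u\sqrt pb_j}$ and $W_i=p^{-1}\sum_ja_jh_t(z_{ij})$, so that $W_m=\Psi(t,u)$. We have
\[
W_\tau-W_0=\sum_{i=1}^m\mathbf 1_{\Omega_{i-1}}(W_i-\E_iW_i)+\sum_{i=1}^m\mathbf 1_{\Omega_{i-1}}(\E_iW_i-W_{i-1}).
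\]
The first sum has orthogonal terms. By \eqref{eq:var}, its $L^2$ norm is at most $M\Lambda\ell^{-1/4}\le\Lambda L^3\eta$. By \eqref{eq:drift} and Lemma \ref{lem:h}, the $L^1$ norm of the second sum is at most
\[
\Lambda L^2\eta\max_iq_i+M\Lambda\ell^{-1/2}\le\eta\,e^{\Lambda L^2}.
\]
Also, $\E|W_m-W_\tau|\le\Pb(\Omega_m^c)/\eta\le C\eta$. Finally, $h_t(z_{0j})=e^{\iota tz_{0j}}/(1+\eta^2)$, so \eqref{eq:z0} gives $|W_0-\varphi_{H(b)}(t,u)|\le\eta^2+DL^{-4}$. Adding these bounds proves the lemma.
\end{proof}

From now on, $f_0$ is the probability density proportional to $\{\sin(x/4)/x\}^4$. It is even, it has a finite second moment, and its Fourier transform vanishes outside $[-1,1]$.

\begin{lem}\label{lem:smooth}
Let $P$ and $Q$ be probability measures on $\R^2$, with $\int\|x\|^2dP\le\sigma^2$. For $L\ge1$,
\[
\rho^2(P,Q)\le C\Big(\frac{1+\sigma^2}L+L\int_{[-L,L]^2}|\varphi_P-\varphi_Q|\Big).
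\]
\end{lem}

\begin{proof}
Let $f$ be $1$-Lipschitz with $|f|\le1$, and put $\chi(x)=\min\{1,(\sqrt L+1-\|x\|)_+\}$. Then $f\chi$ is $2$-Lipschitz and $\int|f\chi|\le4\pi L$. Convolution with the density $L^2f_0(Lx_1)f_0(Lx_2)$ changes $f\chi$ by at most $C/L$. The Fourier transform of the convolution is bounded by $4\pi L$ and vanishes outside $[-L,L]^2$. By Fourier inversion,
\[
\Big|\int f\chi\,d(P-Q)\Big|\le\varepsilon:=\frac CL+CL\int_{[-L,L]^2}|\varphi_P-\varphi_Q| .
\]
We have $\int(1-\chi)dP\le\sigma^2/L$. Taking $f=1$ gives $\int(1-\chi)dQ\le\sigma^2/L+\varepsilon$. Thus $|\int f\,d(P-Q)|\le2\varepsilon+2\sigma^2/L$ for every such $f$. Finally, $\rho^2(P,Q)\le4\sup_f|\int f\,d(P-Q)|$ [cf.\ Dudley (2002), Section 11.3].
\end{proof}

\begin{lem}\label{lem:mu}
Let $U$ have the law $\mu$ with density $f_0(x)(1+\sin3x)$, and let $Z$ be an independent standard normal variable. Then $\sigma_\mu^2=\E U^2<\infty$ and $\E\sin3U=1/2$. For $s>0$, the total variation distance between the laws of $U+sZ$ and $-U+sZ$ is at most $Ce^{-s^2}$.
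\end{lem}

\begin{proof}
The first two claims follow from the properties of $f_0$, because $\int f_0(x)\cos6x\,dx=0$. The distance equals $\int|k_s|$, where $k_s$ is the convolution of $f_0(x)\sin3x$ with the $N(0,s^2)$ density. The Fourier transform of $f_0(x)\sin3x$ is bounded by $1$ and supported in $2\le|t|\le4$. Hence $|k_s|\le e^{-2s^2}$, and the region $|x|\le e^{s^2}$ contributes at most $2e^{-s^2}$. By Chebyshev's inequality, its complement contributes at most $(C+s^2)e^{-2s^2}$.
\end{proof}

\begin{lem}\label{lem:twoprior}
Consider two sequences of priors, labelled $+$ and $-$, that give $\mathcal P(K)$ probability tending to one. Suppose that the total variation distance between the two marginal laws of the data tends to zero. Let $f_n$ be functions with uniformly bounded Lipschitz constants and $|f_n|\le\tau_n\le1$, such that
\[
\liminf\ \tau_n^{-1}\Big(\E_+\!\int f_n\,dH^0-\E_-\!\int f_n\,dH^0\Big)>0 .
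\]
Then $\liminf R_n/\tau_n>0$.
\end{lem}

\begin{proof}
By Strassen's coupling theorem [cf.\ Dudley (2002), Section 11.6], we have $|\int f_n\,d(P-Q)|\le C'\rho(P,Q)$, with $C'$ independent of $n$. So an estimator $\tilde H$ with maximal risk $R$ satisfies $\E_\pm|\int f_n\,d(\tilde H-H^0)|\le C'R+o(\tau_n)$. The two expectations of $\int f_n\,d\tilde H$ differ by $o(\tau_n)$. The displayed difference of expectations is therefore at most $2C'R+o(\tau_n)$, uniformly in $\tilde H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $L=2$, the bound is trivial because $\rho\le1$. Otherwise $L=(\log\ell)^{c_0/\log\kappa}$ and $d\le7K^4\log L$. For small $c_0$ we then have $d\le N$, and the quantity $\Lambda=\kappa^{Cd}$ in Lemma \ref{lem:cf} satisfies
\[
\Lambda L^2\le(\log\ell)^{7CK^4c_0+2c_0/\log2}\le\sqrt{\log\ell}.
\]
Hence $\eta e^{\Lambda L^2}\le CL^{-4}$. Integrating the bound of Lemma \ref{lem:cf} gives $\E[J(H(b))\mid\mathscr E]\le C(1+D)L^{-2}$. By the definition of $\hat H$,
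\[
\int_{[-L,L]^2}|\varphi_{\hat H}-\varphi_{H(b)}|\le2J(H(b))+L^{-2}.
\]
The second moment of $H(b)$ is $D^2+\|b\|^2$, so Lemma \ref{lem:smooth} gives the stated bound.

Finally, suppose that $p\to\infty$ and $\log\kappa=o(\log\log p)$. Then eventually $p/\log p\le\ell\le p$. So $\log\log\ell/\log\kappa\to\infty$, and $L\to\infty$.
\end{proof}

For the next two proofs, couple $H(\hat\beta)$ and $H(b)$ through the index $j$. The mean squared displacement is at most $2N\|\hat\beta-b\|^2/p$. By Markov's inequality,
\begin{equation}\label{eq:couple}
\rho\big(H(\hat\beta),H(b)\big)\le\big(2N\|\hat\beta-b\|^2/p\big)^{1/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lasso}]
Let $I=\{m+1,\dots,n\}$, let $X$ be the full design matrix, and put $s=\lfloor c_1n\rfloor$. With probability tending to one uniformly over $\mathcal P(K)$, we have $\|X\|^2\le Cn$, $\|y\|^2\le Cn$, and the conclusion of Lemma \ref{lem:design}(iii). We work on this event.

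(a) Comparing the Lasso criterion at $b$ and at $0$ gives $\|X_Ib\|\le2\|y\|$ and $\|b\|_1\le\|y\|^2/\lambda_n$. Let $b^{(s)}$ keep the $s$ coordinates of $b$ that are largest in absolute value, or all of them if $p\le s$. Then $\|b-b^{(s)}\|\le\|b\|_1/\sqrt s\le C/\lambda_0$, and
\[
c\sqrt n\,\|b^{(s)}\|\le\|X_Ib\|+\|X\|\,\|b-b^{(s)}\| .
\]
Thus $\|b\|\le K'$ for a constant $K'\ge K$.

If $p>c_1n$, then $D$ is bounded. If $p\le c_1n$, the Karush--Kuhn--Tucker (KKT) conditions give $X_I'X_I(b-\beta)=X_I'\epsilon_I-\lambda_n\nu/2$ with $\max_j|\nu_j|\le1$. Since $\E\|X_I'\epsilon_I\|^2\le Cnp$, Lemma \ref{lem:design}(iii) gives $\|b-\beta\|=O_p(\sqrt{p/n})$. So $D=O_p(1)$ in both cases. As $\mathcal P(K)\subseteq\mathcal P(K')$, Theorem \ref{thm:main} proves (a).

(b) At every non-zero coordinate of $\hat\beta_n$, the corresponding coordinate of $X'(y-X\hat\beta_n)$ has absolute value $\lambda_n/2$. Hence $\hat\beta_n$ has at most $4\|X\|^2\|y\|^2/\lambda_n^2\le Cn/\lambda_0^2$ non-zero coordinates. The same holds for $b$. Under either hypothesis, $v=\hat\beta_n-b$ therefore has at most $c_1n$ non-zero coordinates.

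Subtract the two KKT conditions and take the inner product with $v$. Monotonicity of the subdifferential gives
\[
cn\|v\|^2\le\|Xv\|^2\le v'\sum_{i\le m}X_ir_i .
\]
On $\{\|b\|\le K'\}$, the conditional expectation of $\|\sum_{i\le m}X_ir_i\|^2$ given $\mathscr E$ is $O(mp+m^2\|b-\beta\|^2)$. Hence
\[
(N/p)\|v\|^2=O_p\big(m/n+(m/n)^2D^2\big)=O_p(m/n).
\]
Part (b) now follows from (a) and \eqref{eq:couple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inf}]
By Theorem \ref{thm:main} and Markov's inequality, $\rho(\hat H,H(b))<L^{-1/4}$ with the stated probability. Write $H=H(\hat\beta)$. On that event, \eqref{eq:couple} gives, for every Borel set $B$,
\begin{equation}\label{eq:sand}
H(B)\le\hat H(B^\delta)+\delta,\qquad\hat H(B)\le H(B^\delta)+\delta .
\end{equation}
The second inequality, with $B=\{|t|\le\hat q(1-\alpha+\delta)\}$, gives the coverage. The first, with $B=\{|t|\le q(1-\alpha+2\delta)\}$, gives $\hat q(1-\alpha+\delta)\le q(1-\alpha+2\delta)+\delta$. Each claim is trivial if the quantile defining $B$ is infinite. This proves (a).

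For (b), \eqref{eq:sand} gives $V(u)\le\hat V(u)\le p\{H(B_u^{2\delta})+2\delta\}$. Let $u\ge2\delta$. If $(t,a)$ is within distance $2\delta$ of a point of $B_u$, then $a$ has the same sign as the second coordinate of that point. Consequently $|a|>u-2\delta$ and $\mathrm{sgn}(a)(a-t\sqrt{p/N})\le2\sqrt2\,\delta<3\delta$. So the condition in (b) implies $\hat V(u)\le\alpha|S_u|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Both upper bounds follow from Theorem \ref{thm:main} with $b=0$ and $m=\lfloor n/2\rfloor$, since then $D\le K^{3/2}$. In proving the lower bounds we may increase $n$, because an estimator can discard observations. Let $u\in\R^p$ have independent coordinates with law $\mu$.

\medskip
\emph{The lower bound in (b).} Take $n=\lfloor Kp\rfloor$ and $\tau=(4K\log p)^{-1/2}$. Under the prior $\pm$, let $v=\pm\tau u/\sqrt p$, $y_i\sim N(0,1)$, and $X_i\mid y_i\sim N(y_iv,I)$. Given $v$, this is a Gaussian linear model with covariance $I+vv'$ and $\beta=v/(1+\|v\|^2)$. Since $\|v\|\to0$ in probability, the model lies in $\mathcal P(K)$ with probability tending to one.

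Given $y$, the statistic $X'y/\|y\|^2\sim N(v,I/\|y\|^2)$ is sufficient for $v$. On $\{\|y\|^2\le2n\}$, its coordinates multiplied by $\sqrt p/\tau$ have the form $\pm u_j+sZ_j$, with $s^2\ge2\log p$. By Lemma \ref{lem:mu}, the two laws of the data are within $C/p+o(1)$ in total variation. For $f(x)=\tau\sin(3x/\tau)$, the law of large numbers gives $\tau^{-1}\int f\,dH^0\to\pm1/2$ in probability. Lemma \ref{lem:twoprior} yields $R_n\ge c\tau$.

\medskip
\emph{Necessity in (a).} If the condition fails, then $p/n\ge(\log p)^a$ along a subsequence, for some $a>0$. We work along this subsequence and take $n=\lfloor p/(\log p)^a\rfloor$. Fix an integer $k$ with $a(k-1)>1$. Split the covariates into $k$ blocks of size $q=\lfloor p/k\rfloor$. Any remaining covariates are independent standard normal variables with zero coefficients.

We hide a vector in the last block, in such a way that each intervening block multiplies the variance of the noise through which it is seen by at least $q/n$. Define
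\[
s_1=0,\qquad s_{r+1}^2=(q/n)(1+s_r^2).
\]
Then $s_k^2\ge(q/n)^{k-1}$, so $s_k^2/\log p\to\infty$.

\emph{Step 1: the priors.} Under the prior $\pm$, let $v_k=\pm(u_1,\dots,u_q)'/(\sigma_\mu\sqrt q)$. Let $v_1,\dots,v_{k-1}$ be $N(0,I_q/q)$ vectors, and let $V_1,\dots,V_{k-1}$ be $q\times q$ matrices with independent $N(0,1/q)$ entries. All these are independent. For $r<k$, put
\[
U_r=\tfrac12v_rv_{r+1}'+V_rM_r^{1/2},\qquad M_r=I-\frac{s_r^2}{4(1+s_r^2)}\,v_{r+1}v_{r+1}',
\]
except that $M_r=I$ if $\|v_{r+1}\|>2$. Given these parameters, an observation is generated from independent standard normal $y\in\R$ and $z^{(1)},\dots,z^{(k)}\in\R^q$ by
\[
x^{(1)}=yv_1+z^{(1)},\qquad x^{(r+1)}=z^{(r+1)}+\tfrac1{10}U_r'z^{(r)} .
\]
Write this as $x=y\theta+Bz$, where $\theta=(v_1',0,\dots,0)'$ and $B$ is block lower bidiagonal with identity diagonal blocks. This is a Gaussian linear model with covariance $\Sigma=BB'+\theta\theta'$, coefficient vector $\beta=\Sigma^{-1}\theta$, and error variance at most $1$.

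We have $\|v_r\|\to1$ and $\|V_r\|\to2$ in probability. So, with probability tending to one, $\|B-I\|\le0.3$, the eigenvalues of $\Sigma$ lie in $[0.49,4]$, and $\|\beta\|\le3$. The model then belongs to $\mathcal P(4)\subseteq\mathcal P(K)$.

\emph{Step 2: the data do not distinguish the priors.} Let $Z_r$ be the $n\times q$ matrix whose rows are the $n$ copies of $z^{(r)}$. Define
\[
\mathcal D_1=(y_1,\dots,y_n,v_1),\qquad\mathcal D_{r+1}=(\mathcal D_r,Z_r,Z_rU_r).
\]
The data are a function of $\mathcal D_k$ and independent noise. Let $\Theta_k=v_k$ and $\Theta_r=(v_r,U_r,\Theta_{r+1})$ for $r<k$. Put $\tilde v_r=v_r+s_r\xi_r$, where $\xi_r\sim N(0,I_q/q)$ is independent of everything else.

We claim that, for each $r\le k$, there is a randomized map $\mathcal K_r$, the same for both priors, such that
\begin{equation}\label{eq:claim}
(\mathcal D_r,\Theta_r)\ \text{ and }\ (\mathcal K_r(\tilde v_r),\Theta_r)\ \text{ have laws within $o(1)$ in total variation.}
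\end{equation}
This is clear for $r=1$, as $\tilde v_1=v_1$. Suppose that it holds for some $r<k$. Since $Z_r$ is independent of $(\mathcal D_r,\Theta_r)$, we may replace $\mathcal D_{r+1}$ by $(\mathcal K_r(\tilde v_r),Z_r,Z_rU_r)$ at a cost of $o(1)$.

Condition on $\Theta_{r+1}$ and write $v=v_{r+1}$. We may assume that $\|v\|\le2$. The rows of $(\tilde v_r,U_r)$ are then independent centred Gaussian vectors with covariance
\[
\frac1q\begin{pmatrix}1+s_r^2&v'/2\\ v/2&I+vv'/\{4(1+s_r^2)\}\end{pmatrix}.
\]
Gaussian regression on the first coordinate gives
\[
U_r=\frac{\tilde v_rv'}{2(1+s_r^2)}+W,
\]
where $W$ has independent $N(0,1/q)$ entries and is independent of $\tilde v_r$. The conditional law of $(\tilde v_r,W,Z_r)$ does not depend on $\Theta_{r+1}$.

Let $\Pi$ be the orthogonal projection on the row space of $Z_r$, and put $e=\Pi\tilde v_r/\{2(1+s_r^2)\}$. Then $Z_rU_r=Z_r(W+ev')$. The variable $s_{r+1}^2\|e\|^2$ has the law of $\chi_n^2/(4n)$, so it is at most $1$ with probability tending to one. On that event, given $(\tilde v_r,Z_r,\Theta_{r+1})$, the matrix $W+ev'$ has the same law as
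\[
(I-s_{r+1}^2ee')^{1/2}W+e\,\tilde v_{r+1}' .
\]
Indeed, both matrices have mean $ev'$ and independent Gaussian columns with covariance $I_q/q$. The last display involves $\Theta_{r+1}$ only through $\tilde v_{r+1}$. So $\mathcal K_{r+1}$ can draw $(\tilde v_r,W,Z_r)$ from their fixed law, and return $\mathcal K_r(\tilde v_r)$, $Z_r$, and the product of $Z_r$ with that display. On the exceptional event it returns a fixed value. This proves \eqref{eq:claim}.

By \eqref{eq:claim} with $r=k$ and Lemma \ref{lem:mu}, the total variation distance between the two laws of the data is at most $Cq\exp(-\sigma_\mu^2s_k^2)+o(1)$. This tends to zero.

\emph{Step 3: the priors give different distributions of coefficients.} Let $t=B^{-1}\theta$. Its blocks are $t_1=v_1$ and $t_{r+1}=-U_r't_r/10$. By the Sherman--Morrison formula, $\beta=(B')^{-1}t/(1+\|t\|^2)$. The last block of $\beta$ is therefore $t_k/(1+\|t\|^2)$.

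The vector $g_r=V_r't_r/\|t_r\|$ is $N(0,I_q/q)$, independently of $v_1,\dots,v_k$ and $V_1,\dots,V_{r-1}$. Hence $v_{r+1}'g_r\to0$ and $\|M_r^{1/2}g_r-g_r\|\to0$ in probability. It follows that
\[
t_{r+1}=-\tfrac1{10}\big\{\tfrac12(v_r't_r)\,v_{r+1}+\|t_r\|\,g_r\big\}+o_p(1)
\]
in Euclidean norm. By induction, $v_r't_r\to(-1/20)^{r-1}$ and each $\|t_r\|$ converges to a constant, in probability.

Under the prior $+$, the coordinates of $\sqrt p\,\beta$ in the last block therefore equal $A_1u_j+A_2w_j$, up to errors whose mean square over $j$ is $o_p(1)$. Here $A_1\ne0$ and $A_2$ are constants depending only on $k$, and $w=\sqrt q\,g_{k-1}$ is standard normal and independent of $u$. Take $f(x)=\sin(3x/A_1)$. By Lemma \ref{lem:mu}, the average of $f(\sqrt p\beta_j)$ over the last block converges in probability to
\[
\tfrac12\exp\{-9A_2^2/(2A_1^2)\}>0 .
\]

Changing the signs of $v_k$ and $V_{k-1}$ turns the prior $+$ into the prior $-$. It replaces $U_{k-1}$ by $-U_{k-1}$, which has the same effect on the model as changing the sign of $x^{(k)}$. Thus it changes the sign of the last block of $\beta$ and leaves the other blocks unchanged. Since $f$ is odd and bounded,
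\[
\E_+\!\int f\,dH^0-\E_-\!\int f\,dH^0\ \to\ k^{-1}\exp\{-9A_2^2/(2A_1^2)\}>0 .
\]
Lemma \ref{lem:twoprior} with $\tau_n=1$ shows that $R_n$ stays bounded away from zero along the subsequence.
\end{proof}

\section{Conclusion}\label{sec:conc}

A perturbation bootstrap whose weights have mean one and vanishing higher moments estimates the distribution of the Lasso's errors across coordinates. It does so uniformly in the regression vector, under heteroscedasticity, and for an unknown design distribution with $p$ possibly larger than $n$. It yields intervals with the nominal average coverage and control of the false discovery proportion. It works up to $p=n(\log p)^{o(1)}$, and no method works beyond that.

The results have three limitations. First, the rates are logarithmic, which Theorem \ref{thm:sharp} shows to be unavoidable over $\mathcal P(K)$. The tuning also uses the bound $K$, and we make no claim about accuracy at moderate sample sizes. Second, the design is random: for a fixed design with $p>n$, an unrestricted $\beta$ is not identified. Third, when $p/n$ is bounded but not small and $\lambda_0$ is small, we prove consistency only for the Lasso fitted to the $n-o(n)$ retained observations. For the full-sample Lasso in that case, Theorem \ref{thm:inf} remains valid, but we have not shown that the observable margin \eqref{eq:delta} tends to zero.

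\section*{References}
\begin{small}
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Barber, R. F. and Cand\`es, E. J. (2015). Controlling the false discovery rate via knockoffs. \emph{Ann. Statist.} 43.
\item Camponovo, L. (2015). On the validity of the pairs bootstrap for lasso estimators. \emph{Biometrika} 102.
\item Cand\`es, E., Fan, Y., Janson, L. and Lv, J. (2018). Panning for gold: `model-X' knockoffs for high dimensional controlled variable selection. \emph{J. R. Stat. Soc. B} 80.
\item Carroll, R. J. and Hall, P. (1988). Optimal rates of convergence for deconvolving a density. \emph{J. Amer. Statist. Assoc.} 83.
\item Celentano, M., Montanari, A. and Wei, Y. (2023). The Lasso with general Gaussian designs with applications to hypothesis testing. \emph{Ann. Statist.} 51.
\item Chatterjee, A. and Lahiri, S. N. (2010). Asymptotic properties of the residual bootstrap for Lasso estimators. \emph{Proc. Amer. Math. Soc.} 138.
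\item Chatterjee, A. and Lahiri, S. N. (2011). Bootstrapping Lasso estimators. \emph{J. Amer. Statist. Assoc.} 106.
\item Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
\item Choudhury, M. and Das, D. (2026). High dimensional Gaussian and bootstrap approximations in generalized linear models. arXiv:2601.09925.
\item Clart\'e, L., Vandenbroucque, A., Dalle, G., Loureiro, B., Krzakala, F. and Zdeborov\'a, L. (2024). Analysis of bootstrap and subsampling in high-dimensional regularized regression. \emph{Proc. UAI}.
\item Das, D., Chatterjee, A. and Lahiri, S. N. (2019). Higher order refinements by bootstrap in Lasso and other penalized regression methods. arXiv:1909.06649.
\item Das, D. and Lahiri, S. N. (2019). Distributional consistency of the lasso by perturbation bootstrap. \emph{Biometrika} 106. arXiv:1710.10709.
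\item Dudley, R. M. (2002). \emph{Real Analysis and Probability}. Cambridge University Press.
\item El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.} 19.
\item Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. \emph{Ann. Statist.} 19.
\item Fan, Z., Shen, Y., Wang, H. and Wu, Y. (2026). Empirical Bayes linear regression in high dimensions: method of moments and sub-linear sample complexity. arXiv:2608.16771.
\item Javanmard, A. and Javadi, H. (2019). False discovery rate control via debiased Lasso. \emph{Electron. J. Stat.} 13.
\item Jin, Z., Ying, Z. and Wei, L. J. (2001). A simple resampling method by perturbing the minimand. \emph{Biometrika} 88.
\item Kane, D. M., Mehlhorn, K., Sauerwald, T. and Sun, H. (2012). Counting arbitrary subgraphs in data streams. \emph{Proc. ICALP}.
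\item Knight, K. and Fu, W. (2000). Asymptotics for lasso-type estimators. \emph{Ann. Statist.} 28.
\item Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. \emph{Proc. NeurIPS}.
\item Li, Y. and Sur, P. (2023). Spectrum-aware debiasing: a modern inference framework with applications to principal components regression. arXiv:2309.07810.
\item Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.
\item Miolane, L. and Montanari, A. (2021). The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. \emph{Ann. Statist.} 49.
\item Nychka, D. (1988). Bayesian confidence intervals for smoothing splines. \emph{J. Amer. Statist. Assoc.} 83.
\item P\"otscher, B. M. and Leeb, H. (2009). On the distribution of penalized maximum likelihood estimators: the LASSO, SCAD, and thresholding. \emph{J. Multivariate Anal.} 100.
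\item \emph{Semiparametric inference for empirical coefficient functionals with inconsistent high-dimensional nuisance estimates} (2026). arXiv:2612.26386.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods} 18.
\item Tibshirani, R. (1996). Regression shrinkage and selection via the lasso. \emph{J. R. Stat. Soc. B} 58.
\item Tibshirani, R. J. (2013). The lasso problem and uniqueness. \emph{Electron. J. Stat.} 7.
\end{list}
\end{small}

\end{document}
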